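\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\N{\mathbb N}
\def\P{\mathbb P}\def\K{\mathbb K}\def\L{\mathbb L}\def\T{\mathbb T}
\def\cA{\mathcal A}\def\cH{\mathcal H}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\cR{\mathcal R}\def\cU{\mathcal U}
\def\fA{\mathfrak A}\def\fC{\mathfrak C}\def\fM{\mathfrak M}
\def\bQ{\mathbf Q}\def\sX{\mathsf X}\def\sY{\mathsf Y}\def\sA{\mathsf A}\def\se{\mathsf e}
\def\vt{\vartheta}\def\vr{\varrho}\def\ep{\epsilon}\def\om{\omega}
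\def\ev{\mathrm{ev}}\def\vir{\mathrm{vir}}\def\Rep{\mathrm{Rep}}\def\Rel{\mathrm{Rel}}
\def\Hom{\mathrm{Hom}}\def\Ext{\mathrm{Ext}}\def\Pic{\mathrm{Pic}}
\def\lra{\longrightarrow}

\begin{document}

\title{Maximally tangent rational curves and\\ quantum cohomology of moduli of one-dimensional sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The BPS number of degree $d$ rational curves that meet a smooth plane cubic at a single primitive point is known to be the Euler characteristic of the moduli space $M_{d,\chi}$ of one-dimensional sheaves on $\P^2$, divided by $3d$. We show that this equality comes from an isomorphism of schemes: the moduli space of these curves is the Proj of the small quantum cohomology ring of $M_{d,\chi}$. One quantum parameter becomes a $d$-th root of the Tate parameter of the cubic, and the first Chern class becomes the derivative of the curve at the contact point. It follows that, for fixed $d$, the quantum cohomology rings of all the spaces $M_{d,\chi}$ are the expansions of one algebra at different cusps of the modular curve $X_1(d)$, although their classical cohomology rings differ. These rings are semisimple exactly when the curves tangent to a general cubic are logarithmically immersed.
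\end{abstract}

\tableofcontents

\section{Introduction}\label{intro_s}

Suppose $E\subset\P^2$ is a smooth cubic over an algebraically closed field of characteristic zero, and $d\geq3$. Consider the genus zero degree $d$ relative stable maps that meet $E$ only at one marked point $z_1$, with tangency order $3d$. The contact point $P$ satisfies $\cO_E(3dP)\cong\cO_E(d)$. The moduli space of such maps is therefore a disjoint union of pieces $\cM_d(E,P)$, one for each of the $9d^2$ possible points.

\begin{definition}
We say $P$ is \textbf{primitive} if $\cO_E(1)\otimes\cO_E(-3P)$ has order exactly $d$.
\end{definition}

\noindent
At a primitive point there are no reducible curves or multiple covers. The space $\cM_d(E,P)$ is then a finite scheme, and its length is the contribution of $P$ to the relative Gromov-Witten invariant; see \cite[Sec.~4]{CGKT}. Let $\L$ be the cotangent line bundle at $z_1$ and put
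$$
\cR_d(E,P)=\bigoplus_{k\in\Z}H^0\big(\cM_d(E,P),\L^{k}\big).
$$
Once the tangent and normal lines of $E$ at $P$ are trivialized, this graded algebra has two distinguished elements. One is the derivative $v$ of the map at $z_1$, of degree $1$. The other is the leading normal derivative $v^\perp$, which is a unit of degree $3d$.\\

\noindent
Farajzadeh-Tehrani \cite[Thm.~1.6]{FT} proved that the BPS invariants of Gross-Pandharipande-Siebert \cite{GPS} count logarithmically immersed curves for a generic almost complex structure. The integrable complex structure is not known to be generic in this sense. The algebraic curves also carry information that a perturbation destroys, such as their multiplicities and their dependence on $E$. What is known in all degrees is their total number. Let $M=M_{d,\chi}$ be the moduli space of stable sheaves on $\P^2$ with Hilbert polynomial $dm+\chi$, where $\gcd(d,\chi)=1$. It is a smooth projective variety of dimension $d^2+1$ \cite{LP}. Bousseau's proof \cite[Thm.~1.2 and Sec.~1.1]{Bo} of Takahashi's conjecture \cite{T}, together with the $\chi$-independence of Betti numbers \cite[Thm.~0.1]{MS}, gives
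\begin{equation}\label{count_e}
\mathrm{length}\,\cM_d(E,P)=\frac{e(M_{d,\chi})}{3d}\qquad\text{for primitive }P.
\end{equation}
For $d=3,4,5$, this number is $3,16,113$. The proof computes both sides from one scattering diagram, using \cite{Gr}. It does not attach anything on $M$ to an individual curve. In this paper we show that the curves themselves are the points of the spectrum of the quantum cohomology of $M$.\\

\noindent
The space $H^2(M,\Q)$ has a basis $h,\ell$, where $h$ is the pullback of the hyperplane class under the support map $M\to|\cO(d)|$ and, for a universal sheaf $F$,
$$
\ell=\chi\,c_1\big(R\Gamma(F(1))\big)-(\chi+d)\,c_1\big(R\Gamma(F)\big).
$$
We have $c_1(M)=3dh$, and $\ell$ is ample on the fibers of the support map. We weight a curve class $\beta$ by
$$
\bQ^\beta=Q^{h\cdot\beta}p^{\ell\cdot\beta},\qquad \deg Q=3d,\quad\deg p=0;
$$
degrees of cohomology classes are complex degrees. Let $\K$ be the completed algebraic closure of $\C(\!(p)\!)$, and let $QH(M)=H^*(M)\otimes\K[Q]$ be the small quantum cohomology ring.

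\begin{theorem}\label{main_th}
Suppose $d\geq3$ and $\gcd(d,\chi)=1$. Let $E=\K^*/p^{d\Z}$ be the Tate curve, embedded in $\P^2$ with a flex at the origin, and let $P$ be a point with $P^3=(-1)^{d-1}p^\chi$. Then $P$ is primitive, and there is an isomorphism of graded $\K$-algebras
$$
QH(M_{d,\chi})[Q^{-1}]\cong\cR_d(E,P)
$$
that takes $h$ to $v$ and $Q$ to a non-zero scalar multiple of $v^\perp$. In particular,
$$
\mathrm{Proj}\;QH(M_{d,\chi})\cong\cM_d(E,P).
$$
\end{theorem}

\noindent
Concretely, let $\Phi$ be the equation of $E$. The ring $QH(M)[Q^{-1}]$ is generated over $\K[Q^{\pm1}]$ by the coefficients of three polynomials $\varphi_i(t)$ of degree $d$. Apart from a normalization of the first two coefficients, the only relation is that $\Phi(\varphi_0(t),\varphi_1(t),\varphi_2(t))$ equals a fixed multiple of $Q$. Formula (\ref{phi_e}) expresses these polynomials through quantum deformations of tautological classes.\\

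\noindent
The classical cohomology rings of $M_{d,\chi}$ and $M_{d,\chi'}$ are isomorphic only if $\chi'\equiv\pm\chi$ mod $d$ \cite{LMP}. In quantum cohomology, the dependence on $\chi$ is only a choice of cusp. Indeed, a cubic with a primitive point $P$ is the same as an elliptic curve with origin $P$ and a line bundle of order $d$. Thus there is a universal pair over the function field $\C(X_1(d))$. Let $\cR_d$ be its algebra.

\begin{corollary}\label{modular_cr}
For every $\chi$ prime to $d$, the graded algebra $QH(M_{d,\chi})[Q^{-1}]$, with its element $h$, is obtained from $(\cR_d,v)$ by expanding modular functions at a cusp of $X_1(d)$ determined by $\chi$. In particular, every symmetric rational function of degree zero in the eigenvalues of quantum multiplication by $c_1(M_{d,\chi})$, if defined, is the expansion of a modular function for $\Gamma_1(d)$ that does not depend on $\chi$.
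\end{corollary}

\noindent
The second corollary concerns the transversality question above and the expectation, stated in \cite[Sec.~1.1]{CGKT}, that the curves are smooth at $P$ when $E$ is general.

\begin{corollary}\label{immersed_cr}
Suppose $E$ is a general cubic and $P$ is primitive. For every $\chi$ prime to $d$,
\begin{itemize}[leftmargin=*]
\item $QH(M_{d,\chi})$ is semisimple at $Q\neq0$ if and only if all the curves in $\cM_d(E,P)$ are logarithmically immersed, i.e., immersed away from $z_1$;
\item $c_1(M_{d,\chi})$ is invertible in $QH(M_{d,\chi})[Q^{-1}]$ if and only if all of them are smooth at $P$.
\end{itemize}
\end{corollary}

\begin{example}
The case $d=3$ gives an independent check. Here $M$ is a hypersurface of bidegree $(3,1)$ in $\P^2\times\P^9$. By Givental's mirror theorem, the ninth powers of the eigenvalues of $h$ are proportional to
$$
\frac1{s-3\zeta},\qquad\zeta^3=1,\qquad\text{where}\quad s^3=p^{-1}+15+54p+\cdots
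$$
is the inverse mirror map. On the other side, the cubics meeting $E$ only at $P$ form a pencil. Its elliptic surface is that of $x+y+1/xy=s$, and the fiber over $s$ has $j$-invariant $s^3(s^3-24)^3/(s^3-27)=j(p^3)$. The three points of $\cM_3(E,P)$ are the nodal fibers over $3\zeta$. Since the members of the pencil agree to ninth order at $P$, the values of $v^9/v^\perp$ on them are proportional to $1/(s-3\zeta)$.
\end{example}

\noindent
The refinements of (\ref{count_e}) that we know of concern Betti numbers and their relation to higher genus invariants; see \cite{Bo} and the recent \cite{Z}. The closest precedent for an isomorphism of rings is local. Fantechi-G\"ottsche-van Straten \cite{FGS} showed that the multiplicity of a rational curve is the Euler characteristic of its compactified Jacobian. For quasi-homogeneous singularities, Oblomkov-Yun \cite{OY} related the corresponding Artin ring to the cohomology ring of that Jacobian.\\

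\noindent
The proof has four steps. In Section~\ref{Kirwan_s}, we present $M$ by the spaces $H^0(F(n+i))$, $i=0,1,2$, and adapt Woodward's quantum Kirwan map \cite{W,GSW} to this presentation. In Section~\ref{Bethe_s}, we show that the three resulting quantum Chern polynomials are coprime and satisfy Bethe equations of the kind predicted in \cite{NS}. We use Hecke modifications of quasimaps, as do \cite{BDGHK,BT} in other settings. Hall algebras were used to describe classical relations in \cite{FR}. In Section~\ref{cubic_s}, we turn a solution of the Bethe equations into an entire curve in $\P^2-E$ by three sums over partitions, modeled on the characters of Nekrasov-Pestun \cite{NP}. In Section~\ref{limit_s}, we let $n\to\infty$; the entire curves then converge to rational curves of degree $d$.

\begin{remark}
We use (\ref{count_e}) in the last step, to see that a closed embedding is an isomorphism, so we do not obtain a new proof of it. We do not compute the scalar relating $Q$ to $v^\perp$, or the image of the Poincar\'e pairing. We also do not decide whether the equivalent conditions of Corollary~\ref{immersed_cr} hold.
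\end{remark}

\section{Quantum Kirwan map}\label{Kirwan_s}

In this section, we embed $M$ in a stack of quiver representations depending on a large integer $n$. We construct a homomorphism from the cohomology of this stack to the big quantum cohomology of $M$, and show that it approaches the small quantum cohomology as $n\to\infty$. Throughout, $n$ is divisible by $6$.\\

\noindent
A \textbf{representation} consists of vector spaces $U_0,U_1,U_2$ and maps $x_1,x_2,x_3\colon U_i\to U_{i+1}$, $i=0,1$, with $x_jx_k=x_kx_j$. For $e\in\N^3$, let $\Rep_e$ be the space of all maps $x_j$, let $\Rel_e=\Hom(U_0,U_2)^{\oplus3}$, and let $G_e=\prod\mathrm{GL}(U_i)$. The derived stack $\fM_e$ of representations is the derived zero locus of the commutator map $\Rep_e\to\Rel_e$, divided by $G_e$. Its Borel-Moore homology $\cH_e$ is a finitely generated module over $\Lambda_e=H^*(BG_e)$. The stack of short exact sequences has a quasi-smooth map and a proper map
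$$
\fM_{e'}\times\fM_{e''}\longleftarrow\fM_{e',e''}\lra\fM_{e'+e''}.
$$
Pullback followed by pushforward defines the associative Hall product $a*b$, in which $a\in\cH_{e'}$ refers to the subrepresentation. We use virtual pullbacks along quasi-smooth maps as in \cite{Kh}; they are functorial and commute with proper pushforward in Cartesian squares. We write $\ep_0,\ep_1,\ep_2$ for the standard basis of $\Z^3$ and put $\delta=(1,1,1)$.\\

\noindent
A sheaf $F$ gives a representation $U(F)$ with $U_i=H^0(F(n+i))$. For $F\in M$, its dimension is
$$
\gamma=(a_0,a_1,a_2),\qquad a_i=\chi+(n+i)d.
$$
We identify a linear form $\sum w_ie_i$ on $\Z^3/\Z\gamma$ with the class $\sum w_ic_1(U_i)$. Then $h\cdot e=e_0-2e_1+e_2$. Put
$$
\ell'\cdot e=a_0e_1-a_1e_0,\qquad\ell''\cdot e=a_1e_2-a_2e_1,\qquad\om=(\ell'+\ell'')/2.
$$
Since $c_1(R\Gamma(F(m)))$ is quadratic in $m$ with second difference $h$, we have
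\begin{equation}\label{ell_e}
\ell'=\ell+\sigma_nh,\qquad\ell''=\ell'+a_1h,\qquad\sigma_n=n\chi+dn(n+1)/2.
\end{equation}

\begin{lemma}\label{sub_lmm}
Given $L\geq0$, the following holds for $n\gg0$. If $F\in M$ and $U'\subset U(F)$ is a subrepresentation of dimension $e$, then $\ell'\cdot e\geq0$ and $\ell''\cdot e\geq0$. If $\om\cdot e\leq L$, then $U'=U(G)$ for a subsheaf $G\subset F$ in a bounded family that depends only on $L$, and $\om\cdot e\geq1$ unless $G$ is $0$ or $F$.
\end{lemma}

\begin{proof}
Let $m$ be $n$ or $n+1$, and let $W_0\subset H^0(F(m))$ and $W_1\subset H^0(F(m+1))$ be the corresponding spaces of $U'$. With $r=\dim W_1-\dim W_0$, the value of $\ell'$ or $\ell''$ is $N=(\chi+dm)r-d\dim W_0$. Suppose $N\leq2L$. For large $m$, this forces $r\leq d$.

Choose coordinates so that $\pi=(x_1:x_2)$ is defined on the support of $F$. The bundles $\pi_*F$ on $\P^1$ fall into finitely many isomorphism classes. Every non-zero combination of $x_1$ and $x_2$ is injective on $W_0$, so
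$$
G(m)=\mathrm{coker}\big(W_0\otimes\cO_{\P^1}(-2)\lra W_1\otimes\cO_{\P^1}(-1)\big)
$$
defines a rank $r$ bundle $G$ with $H^0(G(m+i))=W_i$. It has a map $G\to\pi_*F$ inducing the given inclusions, and $N=\chi r-d\chi(G)$. Each line bundle summand of $G$ contributes to $W_1$ and so maps non-trivially to $\pi_*F$. The degrees of the summands are thus bounded above, while $\chi(G)$ is bounded below. Hence $G$ and the kernel of $G\to\pi_*F$ lie in finite sets independent of $m$. The kernel has no sections after twisting by $m+1$, so it is zero for large $m$. Since $G(m)$ is globally generated and $x_3W_0\subset W_1$, the subsheaf $G$ is preserved by $x_3$. It is therefore a subsheaf of $F$. By stability, $N\geq1$ unless $G$ is $0$ or $F$, in which case $N=0$.

This proves the two inequalities. If $\om\cdot e\leq L$, the argument applies to both values of $m$. The two subsheaves agree because both are generated by $U_1'$.
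\end{proof}

\noindent
Fix $w\in\Z^3$ with $w\cdot\gamma=1$, and let $\fM\to\fM_\gamma$ be the stack of representations with a trivialization of $\bigotimes(\det U_i)^{w_i}$. Maps to $\fM$ are families of representations up to tensoring with a line bundle. By Beilinson's equivalence, $M$ is an open substack of $\fM$. By Lemma~\ref{sub_lmm}, its points are stable in the sense of King \cite{Ki} for every weight strictly between $\ell'$ and $\ell''$, and semistable for $\ell'$ and $\ell''$.\\

\noindent
Since $\fM$ is a derived stack, the results of \cite{W} do not apply as stated. We give the construction in the form that we need.

\begin{definition}
A \textbf{scaled curve} with $k\leq2$ markings consists of a genus zero nodal curve $C$, a smooth point $\infty$, a vector field $\xi\in H^0(C,\om_C(2\infty)^{-1})$, and points $z_1,\ldots,z_k$, possibly equal, at which $\xi$ does not vanish. A \textbf{scaled quasimap} is a scaled curve with a map $\cU\colon C\to\fM$ such that
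\begin{itemize}[leftmargin=*]
\item the \textbf{base points}, i.e., the points not mapped to $M$, are finite in number, and $\xi\neq0$ at each of them;
\item every component of $\om$-degree zero contains some $z_j$, or at least three points among the nodes and $\infty$.
\end{itemize}
Its class is $\beta=(\deg\cU_i)\in\Z^3/\Z\gamma$.
\end{definition}

\noindent
Semistability provides semi-invariants that do not vanish at a given point of $M$. Hence $\ell'$ and $\ell''$ have non-negative degree on each component, and (\ref{ell_e}) gives
\begin{equation}\label{cone_e}
\om\cdot\beta\geq\frac{a_1}2\,|h\cdot\beta|.
\end{equation}
A component of $\om$-degree zero maps to a point of $M$ \cite[Lmm.~3.2.1]{CKM}.

Let $\fA_k$ be the stack of scaled curves and $\cA_{k,\beta}$ the stack of scaled quasimaps, which is open in the derived mapping stack over $\fA_k$. We show in Appendix~\ref{app_s} that $\fA_k$ is integral of dimension $k-1$ and that $\cA_{k,\beta}$ is a proper Deligne-Mumford stack. The tangent complex $\cU^*T_\fM$ lies in degrees at most $1$, and its first cohomology sheaf is supported at the base points. Thus $H^2(C,\cU^*T_\fM)$ and $H^2(C,\cU^*T_\fM(-z_1))$ vanish. It follows that $\cA_{k,\beta}\to\fA_k$ is quasi-smooth. For $k\geq1$, so is the map
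$$
\rho\colon\cA_{k,\beta}\lra\fA_k\times\fM_\gamma
$$
given by evaluation at $z_1$. The virtual dimension is $\dim M+3d\,h\cdot\beta+k-1$.\\

\noindent
From now on, we give $Q$ a fixed value in $\K^*$, with $|Q|=|p|^\nu$ and $\ell+\nu h$ ample. We put $H=H^*(M,\K)$, with the maximum norm in a homogeneous basis defined over $\Q$. Define $R=R_n$ by
\begin{equation}\label{R_e}
|\bQ^\beta|=|p|^{\om\cdot\beta}R^{3d\,h\cdot\beta}\qquad\forall~\beta.
\end{equation}
By (\ref{ell_e}), $R_n\to\infty$. For $c\in\cH_\gamma$ and $f\in\Lambda_\gamma$, set
$$
\tau_n=\sum_\beta\bQ^\beta\ev_{\infty*}[\cA_{0,\beta}]^\vir,\qquad
\kappa_n(c)=\sum_\beta\bQ^\beta\ev_{\infty*}\rho^!\big([\fA_1]\times c\big),\qquad
\kappa_n(f)=\kappa_n\big(f\cap[\fM_\gamma]^\vir\big).
$$
Let $\star_n$ be the big quantum product at $\tau_n$. In each of these sums, including the one defining $\star_n$, dimension allows only finitely many values of $h\cdot\beta$. The sums therefore converge in $H$ by (\ref{cone_e}). The terms with $\beta=0$ in $\tau_n$, $\kappa_n(f)$, and $\star_n$ are zero, $f|_M$, and the cup product.

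\begin{proposition}\label{kappa_prp}
For $f\in\Lambda_\gamma$, $c\in\cH_\gamma$, $a\in\cH_e$, and $b\in\cH_{\gamma-e}$, we have
\begin{align}
\kappa_n(f\cap c)&=\kappa_n(f)\star_n\kappa_n(c),\qquad\kappa_n(1)=1,\label{hom_e}\\
\kappa_n(b*a)&=\bQ^{e}\,\kappa_n(a*b).\label{trace_e}
\end{align}
\end{proposition}

\begin{proof}
Take the product of the relation (\ref{div_e}) on $\fA_2$ with $c$, apply $\rho^!$, multiply by the pullback of $f$ at $z_2$, and push forward by $\ev_\infty$. The left side gives $\kappa_n(f\cap c)$. Over the $l$-th gluing map on the right side, a scaled quasimap is a stable map to $M$ with $l+3$ markings, with two once-marked and $l$ unmarked scaled quasimaps attached to it. The nodes map to the smooth variety $M$, so the virtual class is the pullback of the product of the virtual classes along the diagonal of $M^{l+2}$, as in \cite{Be}. The sum over $l$ is the definition of $\kappa_n(f)\star_n\kappa_n(c)$. In particular $\kappa_n(1)$ is idempotent. Its term with $\beta=0$ is $1$, so it is invertible and equals $1$.

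By base change, the coefficient of $\bQ^\beta$ in $\kappa_n(a*b)$ is the pushforward of the virtual pullback of $[\fA_1]\times a\times b$ to $\cA_{1,\beta}\times_{\fM_\gamma}\fM_{e,\gamma-e}$. This derived stack parametrizes scaled quasimaps with an exact sequence $0\to U'\to\cU|_{z_1}\to U''\to0$. The kernel $\cU^-$ of $\cU\to U''\otimes\cO_{z_1}$ is a family of representations of class $\beta-(\gamma-e)=\beta+e$. It comes with an exact sequence
$$
0\lra U''\otimes T^*_{z_1}C\lra\cU^-|_{z_1}\lra U'\lra0,
$$
and $T_{z_1}C$ is trivialized by $\xi$. Twisting by a multiple of $z_1$ restores the trivialization of the determinant without changing these fibers. The result is again a scaled quasimap, because $z_1$ is allowed to be a base point and its component is automatically stable. The construction makes sense over derived bases, and performing it twice gives back $\cU$. It is therefore an equivalence
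$$
\cA_{1,\beta}\times_{\fM_\gamma}\fM_{e,\gamma-e}\;\cong\;\cA_{1,\beta+e}\times_{\fM_\gamma}\fM_{\gamma-e,e}
$$
over $\fA_1\times\fM_e\times\fM_{\gamma-e}$ that commutes with $\ev_\infty$. This proves (\ref{trace_e}).
\end{proof}

\noindent
By a \textbf{descendant} we mean a homogeneous polynomial in the symbols $\mathrm{ch}_k(R\Gamma(F(m)))$. It defines an element of $\Lambda_\gamma$ for every $n$, because $\cO(n),\cO(n+1),\cO(n+2)$ form a basis of $K(\P^2)$.

\begin{proposition}\label{limit_prp}
If $f$ is a descendant of degree $k<3d$, then $\kappa_n(f)$ converges as $n\to\infty$ to a class $\kappa(f)\in H^{2k}(M)[\![p]\!]$ with constant term $f|_M$. Moreover, $\kappa(h)=h$, and $\tau_n\to g(p)h$ for some $g\in p\,\Q[\![p]\!]$. Consequently, $\star_n$ converges to the small quantum product $\star$ with parameters $(Qe^{g(p)},p)$.
\end{proposition}

\begin{proof}
For degree reasons, only classes with $h\cdot\beta\leq0$ contribute to $\kappa_n(f)$ and $\tau_n$. Those with $h\cdot\beta<0$ contribute $O(R^{-3d})$ by (\ref{cone_e}) and (\ref{R_e}). It remains to consider a fixed class with $h\cdot\beta=0$ and $\om\cdot\beta=\ell\cdot\beta=L$.

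Let $z$ be a local coordinate at a base point of $\cU$. Let $\overline\cU$ be the family of points of $M$ that agrees with $\cU$ for $z\neq0$, and let $U(F)$ be its fiber at $0$. The images $U^j$ of $\overline\cU\cap z^{-j}\cU$ filter $U(F)$. Symmetrically, $\cU|_0$ has a filtration with the same graded pieces. The base point contributes $\sum_j\dim U^j$ to $\beta$, so $\sum_j\om\cdot\dim U^j\leq L$. By Lemma~\ref{sub_lmm}, the filtration has a bounded number of non-zero steps and comes from subsheaves in a bounded family. Thus $\cU|_0$ corresponds to a one-dimensional sheaf in a bounded family that does not depend on $n$. For $n\gg0$, Beilinson's equivalence therefore identifies $\cA_{k,\beta}$ with one derived stack of families of sheaves, and the coefficient of $\bQ^\beta$ is independent of $n$. This proves convergence.

The support of these sheaves defines a map $C\to|\cO(d)|$ of degree $h\cdot\beta=0$, which is constant. Hence $h$ has the same pullback at $z_1$ and at $\infty$, and $\kappa(h)=h\,\kappa(1)=h$.

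Finally, let $N\subset M$ be the fiber over a smooth plane curve $C_0$, and consider $\ev_\infty^{-1}(N)\subset\cA_{0,\beta}$. The equation of $C_0$ annihilates the sheaves away from the base points, hence everywhere by flatness. Tensoring with line bundles on $C_0$ gives $\ev_\infty^{-1}(N)\cong\Pic^0(C_0)\times\cA'$, where $\cA'$ is a fiber of $\ev_\infty$. In $K$-theory,
$$
R\Hom_{\P^2}(F,F)=R\Hom_{C_0}(F,F)-R\Hom_{C_0}(F,F(d)),
$$
so the class of the obstruction theory over $\fA_0$ is pulled back from $\cA'$. This obstruction theory has a global resolution, being the direct image of a complex of bundles on a projective family of curves. Siebert's formula \cite{S} then expresses the virtual class through its Chern classes and the Segre class of the intrinsic normal cone. Both are pulled back from $\cA'$, and so the virtual class is too. Its dimension is $\dim N-1$, so it vanishes. Thus the coefficient of $\bQ^\beta$ in $\tau_n$ restricts to zero on $N$. Since $\dim N>0$ and $\ell|_N$ is ample, this coefficient is a multiple of $h$. The last claim follows from the divisor equation.
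\end{proof}

\section{Hall algebra and the Bethe equations}\label{Bethe_s}

In this section, $n$ is fixed and products in $H$ are taken with $\star_n$. We derive the Bethe equations from (\ref{trace_e}). The main point is to exclude common roots, for which we need the following lemma. Its second half is the argument used for the attractor invariants of local $\P^2$ in \cite{BDLP}. Indices are taken mod $3$, and
$$
\langle e',e\rangle=\sum_ie_i'(e_{i+1}-e_{i-1}).
$$

\begin{lemma}\label{span_lmm}
Suppose $e\in\N^3$ is not a multiple of any $\ep_i$, and $\eta\in\Q^3$ satisfies $\eta\cdot e=0\neq\eta\cdot\delta$. Then $\cH_e$ is spanned by the products $a*b$ with $a\in\cH_{e'}$ such that either $\langle e',e\rangle<0$, or $\langle e',e\rangle=0$ and $\eta\cdot e'<0$.
\end{lemma}

\begin{proof}
Put $\theta=\langle\cdot,e\rangle+\varepsilon\eta$ for a small rational $\varepsilon>0$. Add three arrows $U_2\to U_0$ dual to the relations, with the potential given by pairing them with the commutators. The modules over the Jacobi algebra are the $\Z/3$-graded $\C[x_1,x_2,x_3]$-modules. We call one of them semistable if $\theta$ is zero on it and non-negative on its submodules. We use two known results.
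\begin{itemize}[leftmargin=*]
\item Dimensional reduction identifies $\bigoplus\cH_e$ with the critical cohomological Hall algebra of this quiver with potential, and the products agree up to sign; see \cite[Thm.~A.1]{D} and Davison's appendix to \cite{RS}. The identification is a Fourier transform in the added arrows. It turns the pushforward from the added arrows that preserve a flag into the refined Euler class of the off-diagonal relations.
\item The critical Hall algebra is spanned by the products, in Harder-Narasimhan order, of lifts of classes from the stacks of semistable modules \cite[Thms.~B and D]{DM}.
\end{itemize}
If there is no semistable module of dimension $e$, it follows that $\cH_e$ is spanned by the products with $\theta\cdot e'<0$, which is the claim.

Since $e$ is not a multiple of $\delta$, the form $\langle\cdot,e\rangle$ is non-zero. It vanishes on $\delta$, so its common kernel with $\eta$ is the line through $e$. Therefore no $\theta_i=\theta\cdot\ep_i$ is zero, and both signs occur. Also, a stable factor $U$ of a semistable module of dimension $e$ has dimension proportional to $e$. After a cyclic relabeling, we may assume $\theta_2>0>\theta_0$. Then
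$$
\dim U=(m+r,m,m+s),\qquad m,r,s\geq0,\quad(r,s)\neq(0,0).
$$
Cubic monomials act on the stable module $U$ by scalars. These vanish because the three dimensions are not all equal. If $\theta_1>0$, all simple quotients of $U$ are at vertex $0$, so $U$ is generated by $U_0$. If $\theta_1<0$, its socle lies in $U_2$. In either case, the vanishing of the cubic monomials forces the arrows $U_2\to U_0$ to be zero. Thus $U$ is a representation in the sense of Section~\ref{Kirwan_s}.

The dual of $\Ext^2(U,U)$, computed for such representations, is the space of arrows $U_2\to U_0$ that make $U$ a Jacobi module. A small multiple of such an element gives a stable module, so it is zero by the previous paragraph. Hence
$$
1\geq\chi(U,U)=2m(r+s)+r^2+3rs+s^2.
$$
This gives $m=0$ and $r+s=1$, contrary to the assumption on $e$.
\end{proof}

\noindent
Let $A_i(t)=\kappa_n\big(\prod_u(t-u)\big)\in H[t]$, where $u$ runs over the Chern roots of $U_i$. Put
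\begin{equation}\label{y_e}
y_0=(-1)^{\chi+d}\bQ^{-\ep_0}\frac{A_2^3}{A_1^3},\qquad
y_1=(-1)^{d}\bQ^{-\ep_1}\frac{A_0^3}{A_2^3},\qquad
y_2=(-1)^{\chi}\bQ^{-\ep_2}\frac{A_1^3}{A_0^3}.
\end{equation}
Their product is $\bQ^{-\delta}=p^d$.

\begin{proposition}\label{Bethe_prp}
The polynomials $A_0,A_1,A_2$ are pairwise coprime in $H[t]$, and
$$
1+y_i\equiv0\mod A_i\qquad\forall~i.
$$
\end{proposition}

\begin{proof}
We extend scalars to $\K$. For two representations, let $[ij]=\prod(u''-u')$, over the Chern roots of $U_i'$ and $U_j''$. The Euler class of $-R\Hom(U',U'')$ is
$$
\se(U',U'')=\frac{[01]^3[12]^3}{[02]^3[00][11][22]}.
$$
If $B_j=\prod(t-u'')$ is the polynomial of $U_j''$ and $b_j$ is its degree, then
\begin{equation}\label{ratio_e}
\frac{\se(U'',U')}{\se(U',U'')}=\prod_i\;\prod_{u\text{ root of }U_i'}(-1)^{b_i+\cdots+b_2}\frac{B_{i+2}(u)^3}{B_{i+1}(u)^3}.
\end{equation}

\noindent
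\emph{Step 1.} Complete $\Lambda_{e'}\otimes\Lambda_{e''}$ at a point where no root of $U'$ equals a root of $U''$. The completion agrees with that of $\Lambda_{e'+e''}$ at the image point, and all the $[ij]$ are units in it. The block diagonal representations are the zero locus of the off-diagonal arrows, whose Euler class is a unit. Hence the pushforward $\oplus_*$ from this locus, in $G_{e'}\times G_{e''}$-equivariant homology, is an isomorphism from the completion of $\cH_{e'}\otimes\cH_{e''}$ to that of $\cH_{e'+e''}$. Multiplying by the Euler class of the upper triangular arrows moves a class on the stack of flags to the same locus. The definition of the product therefore gives
$$
a*b=\oplus_*\bigg(\frac{a\otimes b}{\se(U'',U')\,\Delta}\bigg),
$$
where $\Delta$ is the Euler class of the off-diagonal part of the Lie algebra of $G_{e'+e''}$. The class $\Delta$ is symmetric in $U'$ and $U''$. So, on completions, the product is an isomorphism, and exchanging the factors multiplies $a\otimes b$ by (\ref{ratio_e}).\\

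\noindent
\emph{Step 2.} Fix a $\K$-algebra homomorphism $H\to\K$, and let $T\colon\cH_\gamma\to\K$ be its composition with $\kappa_n$. By (\ref{hom_e}), $T$ is non-zero and is annihilated by the maximal ideal of $\Lambda_\gamma$ given by the roots of the specialized polynomials $A_i$. Let $t_0$ be one of these roots, and let $e$ be the vector of its three multiplicities. We must show that $e$ is a multiple of some $\ep_i$.

The action of $B\C^*$ gives automorphisms of the Hall algebra that translate all Chern roots, so we may assume $t_0=0$. Write $A_i=t^{e_i}B_i$, and take products on the completions that separate the roots at $0$ from the rest. By Step~1, there is $b\in\cH_{\gamma-e}$ such that $T'(a)=T(a*b)$ is a non-zero functional on $\cH_e$. It vanishes on $\Lambda_e^{>0}\cH_e$, hence in all but finitely many degrees. Given $a'\in\cH_{e'}$ and $a''\in\cH_{e-e'}$, move $a'$ to the right end by (\ref{trace_e}) and then back past $b$ by Step~1. We obtain
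\begin{equation}\label{local_e}
T'(a'*a'')=T'\Big(a''*\big(a'\prod_i\prod_{u\text{ root of }U'_i}g_i(u)\big)\Big),\qquad g_i=\pm\bQ^{-\ep_i}\frac{B_{i+2}^3}{B_{i+1}^3}.
\end{equation}
Define $\eta_i$ by $|g_i(0)|=|p|^{-\eta_i}$. Then $\eta\cdot\delta=-d\neq0$.

Let $\cH^0\subset\cH_e$ be the lowest homological degree in which $T'$ is non-zero, regarded as a finite-dimensional vector space over $\Q$. Positive powers of $u$ lower the degree, and a dimension count gives
$$
\deg(a''*a')=\deg(a'*a'')+6\langle e',e\rangle.
$$
Suppose $a'*a''\in\cH^0$. By (\ref{local_e}), $T'(a'*a'')=0$ if $\langle e',e\rangle<0$, and
$$
|T'(a'*a'')|=|p|^{-\eta\cdot e'}\,|T'(a''*a')|\qquad\text{if }\langle e',e\rangle=0.
$$
Taking $e'=e$ gives $\eta\cdot e=0$. The absolute value is trivial on $\Q$, so $|T'|$ attains a positive maximum on $\cH^0$. It is strictly smaller than this maximum on every product listed in Lemma~\ref{span_lmm}. These products cannot span $\cH^0$, so $e$ is a multiple of some $\ep_i$. Thus the resultants of the $A_i$ are units in $H$.\\

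\noindent
\emph{Step 3.} The Euler class of $\Rel_\gamma$ is, up to sign, the cube of the resultant of $A_0$ and $A_2$. By Step~2, we may invert it. Then $\cH_\gamma$ maps isomorphically to the equivariant homology of $\Rep_\gamma$, and products can be computed there by localization. Take $a=f(u)\cap[\fM_{\ep_i}]$ for a polynomial $f$, and $b=[\fM_{\gamma-\ep_i}]^\vir$. We get
$$
a*b=\sum_uf(u)\,\se(U',U'')\cap[\fM_\gamma]^\vir,\qquad b*a=\sum_uf(u)\,\se(U'',U')\cap[\fM_\gamma]^\vir,
$$
where $U'$ has one root $u$ of $U_i$, and $U''$ has the remaining roots. Under $\kappa_n$, the factor $\se(U',U'')$ becomes $G(u)/A_i'(u)$, where $G$ is, up to sign, a monomial in the other two polynomials. By (\ref{ratio_e}) with $b_j=a_j-\delta_{ij}$, the relation (\ref{trace_e}) reads
$$
\mathop{\mathrm{Res}}_{A_i=0}\frac{f\,G\,(1+y_i)}{A_i}\,dt=0\qquad\forall~f.
$$
The residue pairing on $H[t]/(A_i)$ is perfect and $G$ is a unit there. This proves the congruence.
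\end{proof}

\section{Colored partitions and the affine cubic surface}\label{cubic_s}

In this section, we construct an analytic map from a two-dimensional torus to the triple cover of $\P^2-E$. We show that it takes solutions of the Bethe equations to entire curves.\\

\noindent
Let $\vr\in\K$ with $0<|\vr|<1$, and put $q=\vr^3$. The theta functions
$$
\theta_i(X)=\sum_{j\equiv i\ (3)}\vr^{\binom j2}X^j,\qquad i\in\Z/3,
$$
embed $\K^*/q^\Z$ in $\P^2$ with a flex at $X=-1$. It is classical that the image is the Hesse cubic
$$
\Phi(x_0,x_1,x_2)=x_0^3+x_1^3+x_2^3-\psi\,x_0x_1x_2=0,\qquad\psi=\vr^{-1}(1+5q+\cdots).
$$
On the torus $\T=\{Y_0Y_1Y_2=\vr\}$, put $y_i=Y_{i+1}^3$ and
\begin{equation}\label{vt_e}
\vt_i=Y_i\sum_\lambda\;\prod_{(r,s)\in\lambda}y_{i+r+s}=Y_i\sum_\lambda y^{e(\lambda)}.
\end{equation}
The sum is over all Young diagrams $\lambda\subset\N^2$. The box $(r,s)$ has \textbf{color} $i+r+s$ mod $3$, and $e(\lambda)\in\N^3$ counts the boxes of each color.

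Let $S_m$ be the color vector of the staircase $\{r+s<m\}$. Given $\lambda$, let $m$ be the size of the largest staircase that it contains. The numbers of boxes of $\lambda$ on the diagonals $r+s=m,m+1,\ldots$ are at most $m$ and do not increase. Hence
\begin{equation}\label{stair_e}
e(\lambda)=S_m+r_1\ep_{i+m}+r_2\ep_{i+m+1}+k\delta,\qquad m\geq r_1\geq r_2\geq0,\quad k\geq0.
\end{equation}
So $e(\lambda)-k\delta$ is a convex combination of $S_m,S_{m+1},S_{m+2}$, in which $S_m$ has weight $1-r_1/(m+1)$. We have $|y^{S_m}|=|q|^{m^2/6+O(m)}$, locally uniformly. Thus (\ref{vt_e}) converges on all of $\T$ and is analytic in $\vr$ as well. We write $D_j=Y_j\partial/\partial Y_j$, treating the three variables as independent; the differences $D_j-D_k$ are tangent to $\T$.

\begin{proposition}\label{cubic_prp}
The functions
$$
c=\Phi(\vt_0,\vt_1,\vt_2)\qquad\text{and}\qquad J=\det\big(\vt,(D_1-D_0)\vt,(D_2-D_0)\vt\big)
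$$
are non-zero constants on $\T$.
\end{proposition}

\begin{proof}
Fix a point of $\T$, an element $w\in\K^*$, and a root $\vr^{1/4}$. For $s\in\Z$, put $b_s=\vr^sY_s/Y_{s+1}$, so that $b_{s+1}/b_s=y_s$. Let
$$
Z_s=\sum_{k\geq0}w^{2k}\sum b_{s_1}\cdots b_{s_k},
$$
where the inner sum is over $s_1\geq s$ and $s_{j+1}\geq s_j+2$. Then $Z_s=Z_{s+1}+w^2b_sZ_{s+2}$, and $Z_s\to1$ as $s\to+\infty$. So two consecutive $Z_s$ never both vanish.

The densest sequence $s,s+2,\ldots,m$, with $m=s+2k-2$, has product $\vr^{k(k+s-1)}Y_m/Y_{s+1}$. The displacements of any other sequence from it, read from the right, are the rows of a Young diagram with at most $k$ rows. They multiply the product by the monomial that this diagram has in the sum for $\vt_m$. Writing $\vt_m^{[k]}$ for the part of $\vt_m$ with at most $k$ rows, we get
$$
\widetilde Z_s:=w^{s-2}\vr^{(s-1)^2/4}Y_{s+1}Z_s=\sum_{k\geq0,\ m=s+2k-2}w^m\vr^{(m+1)^2/4}\vt_m^{[k]}.
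$$
The recursion becomes
$$
\widetilde Z_s=\widetilde Z_{s+2}+w^{-1}\vr^{(1-2s)/4}\frac{Y_{s+1}}{Y_{s+2}}\,\widetilde Z_{s+1}.
$$
The coefficient tends to zero as $s\to-\infty$, so $\max(|\widetilde Z_s|,|\widetilde Z_{s+1}|)$ is eventually constant and positive. Letting $s\to-\infty$, we see that the two sums
\begin{equation}\label{two_e}
\sum_{m\text{ even}}w^m\vr^{(m+1)^2/4}\vt_m,\qquad\sum_{m\text{ odd}}w^m\vr^{(m+1)^2/4}\vt_m
\end{equation}
do not both vanish.

Suppose $\Phi(\vt)=0$ at our point. Then $\vt$ is a multiple of $\theta(-w^2)$ for some $w$. Substitute $\theta_m(-w^2)$ for $\vt_m$ in (\ref{two_e}), and collect the terms with $m+2j=3N$. Their sum is a multiple of
$$
\sum_{j\in\Z}(-1)^jq^{j(j-1-2N)/2},
$$
which vanishes by the symmetry $j\mapsto1+2N-j$. Both sums in (\ref{two_e}) vanish, a contradiction. So $\Phi(\vt)$ is a nowhere vanishing analytic function on $\T$. Over a non-archimedean field, such a function is a constant times a monomial. It is invariant under cyclic permutation of the $Y_i$, so it is constant.

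The gradient $\nabla\Phi(\vt)$ pairs to $3c$ with $\vt$ and to zero with both derivatives. Hence
$$
J\,\nabla\Phi(\vt)=3c\,(D_1-D_0)\vt\times(D_2-D_0)\vt.
$$
In the Gauss norm of any torus $\{|Y_i|=r_i\}\subset\T$, the right side is at most $|c|\max|\vt_i|^2$. Since the cubic is smooth, the Nullstellensatz bounds $|\nabla\Phi(\vt)|$ below by a fixed positive multiple of $\max|\vt_i|^2$. So $J$ is bounded, and therefore constant. Where all $|Y_i|<1$, the monomial $Y_i$ dominates $\vt_i$, and the cross product is non-zero. Thus $J\neq0$.
\end{proof}

\begin{lemma}\label{entire_lmm}
Suppose $A_0,A_1,A_2$ are monic, pairwise coprime polynomials over a finite $\K$-algebra. Let $Y_i=r_iA_{i+1}/A_i$, with $r_i\in\K$ and $r_0r_1r_2=\vr$, and assume $1+y_i\equiv0$ mod $A_i$ for all $i$. Then
$$
\vt_0,\ \vt_1,\ \vt_2,\qquad\text{and}\qquad\det(\vt,\vt',D_2\vt)+J\,A_1'/A_1
$$
extend to entire functions of $t$. Here the prime denotes $d/dt$.
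\end{lemma}

\begin{proof}
Fix a color $k$, use $(Y_k,Y_{k+1},\vr)$ as coordinates, and write $\vt_i=\sum_Nf_NY_k^N$. We claim that $f_N$ is divisible by $(1+y_k)^N$ for $N>0$. Let $\alpha_j$ and $\rho_j$ be the numbers of addable and removable boxes of $\lambda$ of color $j$. Boxes of one color are never adjacent. The diagrams that agree with $\lambda$ outside color $k$ therefore contribute a monomial times $(1+y_k)^{\alpha_k+\rho_k}$. The identity
$$
\sum_{\text{addable}}\zeta^{r+s}-\sum_{\text{removable}}\zeta^{r+s+2}=1-(1-\zeta)^2\sum_{(r,s)\in\lambda}\zeta^{r+s}
$$
gives $\alpha_j-\rho_{j+1}=\delta_{ij}-e_j+2e_{j-1}-e_{j+1}$. So the exponent of $Y_k$ in the term of $\lambda$ is
$$
\delta_{ik}-\delta_{i,k-1}+3e_{k-1}-3e_{k+1}=(\alpha_k-\rho_{k+1})-(\alpha_{k-1}-\rho_k)\leq\alpha_k+\rho_k,
$$
which proves the claim.

On $|Y_{k+1}|=1$, division by $1+y_k$ preserves the Gauss norm. Thus $\vt_i$ is an everywhere convergent series in $Y_k^{-1}$ and $(1+y_k)Y_k$, with coefficients analytic on $|Y_{k+1}|=1$. Near a root of $A_k$, these two functions of $t$ are regular and $|Y_{k+1}|=1$. Hence $\vt$ is entire.

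In the same coordinates, $D_{k+2}=\vr\partial_\vr$ and $D_k=\vr\partial_\vr+Y_k\partial_{Y_k}$. Both preserve the divisibility, so $D_k\vt$ and $D_{k+2}\vt$ are regular at the roots of $A_k$. The determinant is therefore regular at the roots of $A_0$ and $A_2$. At the roots of $A_1$, the vector $D_0\vt$ is regular. Since
$$
\vt'=\frac{Y_1'}{Y_1}(D_1-D_0)\vt+\frac{Y_2'}{Y_2}(D_2-D_0)\vt,
$$
we have $\det(\vt,\vt',(D_2-D_0)\vt)=JY_1'/Y_1$. The polar part of this at the roots of $A_1$ is $-JA_1'/A_1$.
\end{proof}

\section{Large twist limit and the proof of Theorem~\ref{main_th}}\label{limit_s}

In this section, we apply Lemma~\ref{entire_lmm} to the polynomials of Proposition~\ref{Bethe_prp} and let $n\to\infty$. We take $q=\vr^3=p^d$ and fix $X_P$ with $X_P^3=(-1)^dp^{\chi+d}$. Translation by $-1$ moves the flex $X=-1$ to the origin, and translations of order three are induced by projective transformations. So the Hesse cubic with the point $X_P$ is isomorphic to the pair $(E,P)$ of Theorem~\ref{main_th}. The point $P$ is primitive because $(-1)^{d-1}p^\chi$ has order $d$ in $\K^*/q^\Z$.\\

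\noindent
Define Laurent series in $t^{-1}$ over $(H,\star_n)$ by
\begin{equation}\label{XYA_e}
\sX=\frac{A_0A_2}{A_1^2},\qquad\frac{A_1}{A_0}=\sY\,\sX^n,\qquad A_1=\sA\,\sY^{n+1}\sX^{\binom{n+1}2}.
\end{equation}
The series $\sA,\sY,\sX$ are the images under $\kappa_n$ of the Chern series of $R\Gamma(F(m))$ at $m=0$ and of its first and second differences in $m$. We translate $t$ so that
$$
\sY=t^d+O(t^{d-2}),\qquad\sX=1-\kappa_n(h)\,t^{-1}+O(t^{-2}).
$$
This amounts to a rational normalization of the universal sheaf and does not affect Proposition~\ref{Bethe_prp}. The coefficients of the three series are the images of descendants that do not depend on $n$. By Proposition~\ref{limit_prp}, the first $3d$ coefficients of each converge. We denote the limits of these truncations by $\sX_\infty,\sY_\infty,\sA_\infty$.

Fix $r\in\K$ with $r^3=(-1)^\chi/Q$, and put
\begin{equation}\label{Y_e}
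Y_0=r\,\vr^{\binom n2}X_P^n\,\frac{A_1}{A_0},\qquad Y_1=\vr^nX_P\,\sX\,Y_0,\qquad Y_2=\frac{\vr}{Y_0Y_1}.
\end{equation}
By (\ref{ell_e}), $\bQ^{-\ep_2}=Q^{-1}p^{\sigma_n}$ and $\bQ^{\ep_2-\ep_0}=p^{a_1}$. So $Y_{i+1}^3$ is the function $y_i$ of (\ref{y_e}). By Lemma~\ref{entire_lmm}, we obtain entire functions $\vt_i(t)$ with values in $(H,\star_n)$ and $\Phi(\vt(t))=c$. The constants $c$ and $J$ do not depend on $n$.\\

\noindent
For a Laurent series $f=\sum f_{k,m}t^m$ with $f_{k,m}\in H^{2k}(M,\K)$, put
$$
\|f\|=\max|f_{k,m}|\,R^{k+m}.
$$
By (\ref{cone_e}) and (\ref{R_e}), this norm is submultiplicative for $\star_n$. Moreover, modulo terms of smaller norm, $\star_n$ is the cup product and $A_i$ is the classical Chern polynomial. Hence $t^{-a_i}A_i-1$ has norm at most $1$ and is topologically nilpotent. A Laurent monomial in the $A_i$ of degree $D$ in $t$ therefore has norm $R^D$.

We say $f$ has \textbf{type} $D$ if only terms with $k+m\equiv D$ mod $3d$ occur in it. Types add under multiplication, and $\vt_i$ has type $d$. If $m>D-3d$, this congruence forces $k+m\geq D$. Thus
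\begin{equation}\label{coef_e}
\text{if $f$ has type $D$ and $m>D-3d$, its coefficient of $t^m$ has norm at most $R^{-D}\|f\|$.}
\end{equation}

\begin{lemma}\label{asymp_lmm}
There is $r'\in\K^*$, independent of $n$, such that
$$
\big\|\vt_i-r'\,\sY\,\theta_i(X_P\sX)\big\|=o(R^d),\qquad\big\|D_2\vt_i-\sY\,G_{i,n}(\sX)\big\|=o(R^d),
$$
where the $G_{i,n}$ are Laurent series over $\K$ that converge on the unit circle and are bounded there independently of $n$.
\end{lemma}

\begin{proof}
We measure monomials by the valuation $\log_{|p|}\|\cdot\|$. The valuation of $y_j$ is $-\om\cdot\ep_j$. So those of $y_0,y_1,y_2$ are $a_1/2$, $d$, and $-a_1/2$.

Call the staircase of size $m$ good if $i+m\equiv0$ mod $3$. Its term in $\vt_i$ is $Y_0\vr^{\binom{-m}2}(Y_1/Y_0)^{-m}$. This is immediate for $m\leq2$, and the passage from $m$ to $m+3$ multiplies both expressions by $q^{m+2}y_2/y_0$. By (\ref{Y_e}), the term equals
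\begin{equation}\label{good_e}
r\,\sY\,\vr^{\binom j2}(X_P\sX)^j,\qquad j=n-m.
\end{equation}
These are the terms of $r\sY\theta_i(X_P\sX)$ with $j\leq n$. Let $\mu$ be the least of their valuations; then $|p|^\mu$ is a fixed multiple of $R^d$.

If the staircase of size $m$ is not good, its valuation exceeds that of the next good one by $(m+1)a_1/2$ or by $(m+2)a_1/2-(m+1)d$. It is thus at least $\mu+(m+1)(a_1/2-d)$. Now apply (\ref{stair_e}) to a diagram $\lambda$. Unless $m$ is good and $r_1=0$, the staircases that are not good have total weight at least $1/(m+1)$. The valuation of the term of $\lambda$ is then at least $\mu+a_1/2-d$. Since $a_1\to\infty$, these terms contribute $o(R^d)$.

Each remaining term is $q^k$ times (\ref{good_e}). For such a diagram, the diagonals $m$ and $m+1$ contain the same number of boxes, which is at most $k$. This is possible only if the boxes missing from diagonal $m$ are consecutive. The $3k$ boxes outside the staircase then lie in two regions of bounded size next to the axes. So, for fixed $k$ and large $m$, the number $N_k$ of these diagrams is independent of $m$. The terms with large $k$ or large $|n-m|$ are uniformly small. This proves the first estimate with $r'=r\sum_kN_kq^k$, which is non-zero because $N_0=1$. The second estimate follows in the same way, since $D_2$ multiplies each term by an integer.
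\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_th}]
\emph{Step 1: the curve.} The function $\vt_i$ is entire, has type $d$, and satisfies $\|\vt_i\|=O(R^d)$. Its terms therefore have $k+m=d+3dj$ with $j\geq0$, and their coefficients are $O(R^{-3dj})$. By Lemma~\ref{asymp_lmm} and (\ref{coef_e}), $\vt$ converges on every fixed disk to $r'\varphi$. Here $\varphi$ is a triple of polynomials of degree $d$ over $(H,\star)$ with
\begin{equation}\label{phi_e}
\varphi_i(t)=\sY_\infty(t)\,\theta_i\big(X_P\sX_\infty(t)\big)+O(t^{-2d}).
\end{equation}
Since $\kappa(h)=h$, we get
\begin{equation}\label{slice_e}
\varphi(t)=\theta(X_P)\,t^d-h\,X_P\theta'(X_P)\,t^{d-1}+\cdots,\qquad\Phi(\varphi(t))=c':=c/r'^3\in\K^*.
\end{equation}

Since $P$ is primitive, every map in $\cM_d(E,P)$ has domain $\P^1$ and no automorphisms. Placing $z_1$ at $t=\infty$, a family of such maps is locally a triple of degree $d$ polynomials on which $\Phi$ is an invertible constant. The contact point is constant in the family, because it lies in the reduced scheme of solutions of $\cO_E(3dP)\cong\cO_E(d)$. We scale the triple so that its leading coefficient is $\theta(X_P)$. The next coefficient then lies in the span of $\theta(X_P)$ and $\theta'(X_P)$, and a unique translation of $t$ makes it $-vX_P\theta'(X_P)$. The remaining freedom, the scaling of $t$, is the choice of a tangent vector at $z_1$. Thus $\cR_d(E,P)$ is the coordinate ring of the scheme of normalized triples, and $v^\perp$ is the value of $\Phi$. Other trivializations of the tangent line of $E$ are accounted for by a graded rescaling. So (\ref{slice_e}) defines a homomorphism of $\Z/3d$-graded algebras
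\begin{equation}\label{map_e}
\cR_d(E,P)/(v^\perp-c')\lra(H,\star),\qquad v\longmapsto h.
\end{equation}
Its image $B$ is generated by the coefficients of $\varphi$.\\

\noindent
\emph{Step 2: surjectivity.} The map $X\mapsto[\theta(X)]$ is an immersion. So (\ref{phi_e}) shows that $B$ contains the coefficients of $\sX_\infty$, and then those of $\sY_\infty$. We show that it also contains those of $\sA_\infty$.

Let $(i,j,l)$ be a cyclic permutation of $(0,1,2)$ with $|\theta_i(X_P)|$ minimal, and let $\Phi_i=\partial\Phi/\partial x_i$. Since $d\nmid\chi$, each of the three theta functions has a single dominant term on $|X|=|X_P|$. Since $|\psi|>1$, so does $\Phi_i(\theta)=3\theta_i^2-\psi\theta_j\theta_l$. By Lemma~\ref{asymp_lmm}, $\Phi_i(\vt)$ is therefore a fixed constant times $t^{2d}(1+\varepsilon)$, with $\varepsilon$ topologically nilpotent and $\|\varepsilon\|\leq1$.

Let a dot denote $\vr\,d/d\vr$. The pairings of $\nabla\Phi(\vt)$ with $\vt$, $\vt'$, and $D_2\vt$ are $3c$, $0$, and $\dot c+\dot\psi\,\vt_0\vt_1\vt_2$. Hence
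$$
\det(\vt,\vt',D_2\vt)=
\underbrace{\frac{3c\,(\vt_j'D_2\vt_l-\vt_l'D_2\vt_j)}{\Phi_i(\vt)}}_{\textstyle I_1}
+\underbrace{\frac{(\dot c+\dot\psi\,\vt_0\vt_1\vt_2)(\vt_j\vt_l'-\vt_l\vt_j')}{\Phi_i(\vt)}}_{\textstyle I_2}.
$$
Fix $0\leq k<3d$ and consider the coefficient of $t^{-k-1}$ on the circle $|t|=R$.
\begin{itemize}[leftmargin=*]
\item By Lemma~\ref{asymp_lmm}, $I_1$ equals $K_n(\sX)\sX'/\sX+L_n(\sX)\sY'/\sY$ up to an error of type $-1$ and norm $o(R^{-1})$. Here $K_n$ and $L_n$ are Laurent series that are uniformly bounded on the unit circle. By (\ref{coef_e}), the error contributes $o(1)$. The main term contributes a $\star_n$-polynomial of weighted degree $k$, with bounded coefficients, in the coefficients of $\sX$ and $\sY$. Its distance from $B$ tends to zero.
\item Choose a fixed radius $R_0$ at which the leading term of the polynomial $\Phi_i(\varphi)$ dominates at every point of $\mathrm{Spec}(H,\star)$. For large $n$ and at every point of $\mathrm{Spec}(H,\star_n)$, the term $t^{2d}$ of the entire function $\Phi_i(\vt)$ dominates on both circles $|t|=R_0$ and $|t|=R$. So this function has no zeros between them, and $I_2$ has the same Laurent expansion on both. On $|t|=R_0$, it converges to the expansion at infinity of the same expression in $r'\varphi$, whose coefficients lie in $B$.
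\end{itemize}
By Lemma~\ref{entire_lmm}, the distance from $B$ of the coefficient of $t^{-k-1}$ in $A_1'/A_1$ tends to zero. Integers have absolute value at most $1$, so (\ref{XYA_e}) gives the same statement for $\sA'/\sA$. The latter coefficient converges and $B$ is closed. Thus $B$ contains the coefficients of $\sA_\infty$.

We have shown that $B$ contains $\kappa(f)$ for the normalized classes $f=\mathrm{ch}_k(R\Gamma(F(m)))$ with $k<3d$. By Pi-Shen \cite[Thm.~0.2]{PS}, the ring $H^*(M,\Q)$ is generated by such classes with $k\leq d$. Modulo the maximal ideal of the valuation ring of $\K$, the class $\kappa(f)$ is $f|_M$ and $\star$ is the cup product. By Nakayama's lemma, $B=H$.\\

\noindent
\emph{Step 3: conclusion.} The source of (\ref{map_e}) has dimension $3d\cdot\mathrm{length}\,\cM_d(E,P)$. The target has dimension $e(M)$, as $M$ has no odd cohomology. These agree by (\ref{count_e}), which holds over $\K$ by the Lefschetz principle. So (\ref{map_e}) is an isomorphism. By Proposition~\ref{limit_prp}, $(H,\star)$ is the quotient of $QH(M)$ obtained by giving the variable $Q$ a non-zero value. A graded algebra with a unit of degree $3d$ is recovered from such a $\Z/3d$-graded quotient, so (\ref{map_e}) lifts to the required graded isomorphism. Since $QH(M)/(Q)$ is finite-dimensional, $Q$ has no zeros on $\mathrm{Proj}\,QH(M)$. The last statement follows by taking the parts of degree zero.
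\end{proof}

\begin{proof}[Proofs of Corollaries~\ref{modular_cr} and~\ref{immersed_cr}]
The Tate curve with the point $(-1)^{d-1}p^\chi$ of order $d$ defines an embedding $\C(X_1(d))\to\C(\!(p)\!)$, namely the expansion at a cusp. The pair $(E,P)$ is the base change of the universal pair, and the formation of $\cR_d$ commutes with base change. This proves Corollary~\ref{modular_cr}.

The properties in Corollary~\ref{immersed_cr} can likewise be tested on the Tate curve. Semisimplicity means that $\cM_d(E,P)$ is reduced. The locally free part of the logarithmic normal sheaf of a curve has negative degree, so the tangent space consists of the sections of its torsion part. It vanishes exactly for logarithmic immersions; compare \cite[Lmm.~2.4]{FT}. Finally, $v$ is a unit exactly when every map is an immersion at $z_1$, which is the only point over $P$.
\end{proof}

\appendix
\section{Moduli of scaled quasimaps}\label{app_s}

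In this appendix, we prove the two facts about scaled curves and quasimaps used in Section~\ref{Kirwan_s}. They are variants of results in \cite{W,GSW}, where the scaling is the one-form dual to $\xi$. Let $\fC_m$ be the stack of genus zero nodal curves with $m$ markings. Attaching scaled curves to all but one of the markings, and extending their vector fields by zero, defines finite maps
$$
\iota_l\colon\fC_{l+3}\times\fA_1\times\fA_1\times\fA_0^{\,l}\lra\fA_2,\qquad l\geq0.
$$

\begin{lemma}
The stack $\fA_k$ is integral of dimension $k-1$. If $\fA_1\subset\fA_2$ denotes the locus $z_1=z_2$, there is a rational equivalence
\begin{equation}\label{div_e}
[\fA_1]\sim\sum_{l\geq0}\frac1{l!}\,\iota_{l*}\big[\fC_{l+3}\times\fA_1\times\fA_1\times\fA_0^{\,l}\big].
\end{equation}
\end{lemma}

\begin{proof}
Root the dual tree of $C$ at the component containing $\infty$. Working outward from the root and computing degrees, we see that $\xi$ vanishes on each component that is not a leaf. On a leaf, with its node at $w=\infty$, it is an arbitrary multiple of $\partial_w$. The bundle $\om_C(2\infty)^{-1}$ has Euler characteristic $1$ and $\dim\fC_1=-2$. So $\fA_k$ is locally cut out of a smooth stack with expected dimension $k-1$. The stratum with $m\geq1$ nodes and $j\leq m$ leaves has dimension $k-2-m+j\leq k-2$. Hence $\fA_k$ is a local complete intersection in which the smooth curves are dense, and it is integral. Its boundary divisors consist generically of a root with leaves attached directly to it.

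Near a general point of such a divisor, let $z$ be a coordinate on the root and write $\xi=s\partial_z$. The leaves have coordinates $(z-c_j)/t_j$, where the $t_j$ smooth the nodes. Each $s/t_j$ is a unit, so $s$ is a uniformizer. The rational function $(z(z_1)-z(z_2))/s$ on $\fA_2$ does not depend on the choice of $z$. It has a simple zero along $\fA_1$ and simple poles along the boundary divisors that separate $z_1$ from $z_2$. It has no other zeros or poles. The map $\iota_l$ has degree $l!$ onto the divisor with $l$ unmarked leaves.
\end{proof}

\begin{lemma}
The stack $\cA_{k,\beta}$ is a proper Deligne-Mumford stack.
\end{lemma}

\begin{proof}
By stability and (\ref{cone_e}), there are finitely many possibilities for the dual tree and the classes of the components. Quasimaps of fixed class on a fixed curve are bounded, by \cite[Thm.~3.2.5]{CKM} applied to $\Rep_\gamma$ with a generic weight near $\om$. So the stack is of finite type. Automorphism groups are finite: on a leaf with $\xi\neq0$ they act by translations, which preserve neither a marking nor a quasimap of positive degree.

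We check the valuative criterion over a discrete valuation ring, allowing finite extensions. The components of the generic fiber can be treated separately. A component with $\xi=0$ is a stable map to $M$ and has a unique limit. On a component with $\xi\neq0$, choose a coordinate with $\xi=\partial_z$, and let $u$ be the map to $M$ obtained by extending across the base points. A nodal model of this component is given by a finite tree of closed disks in the $z$-line. The field $\xi$ extends if and only if all the radii are at least $1$. It is then non-zero exactly on the components of radius $1$. Call a disk essential if $u$ has non-constant reduction on it. There are finitely many essential disks, by the existence of the stable map limit.

Take the essential disks of radius greater than $1$, and the disks of radius $1$ that contain an essential disk, a base point, or a marking. Add the smallest disk containing any two of these. On the resulting model, $u$ is defined outside finitely many points of the special fiber, at which $\xi\neq0$. The base points and markings also specialize to points where $\xi\neq0$. Gluing $u$ to the given family on the generic fiber defines $\cU$ outside finitely many regular points of a surface. The bundles, the arrows, and the trivialization extend uniquely across these points.

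A component of radius $1$ has degree zero exactly when it maps to a point of $M$. This happens exactly when its disk contains no essential disk and no base point. So the limit is stable. Conversely, every stable limit must contain the listed disks, since base points and markings can occur only where $\xi\neq0$. If it had further components, one of them would have degree zero, no marking, and at most two special points. The limit is therefore unique.
\end{proof}

\end{document}
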